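# Fundamental groups of surfaces with $K^2<\frac{11}{3}\chi$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the topological fundamental group of a minimal complex surface of general type with $K^2<\frac{11}{3}\chi$ is finite or virtually a surface group. It is finite if $p_g=0$ and $K^2\le 3$, and this bound is sharp. In particular, every numerical Godeaux surface with $H_1=0$ is simply connected.

## 1. Introduction

Let $S$ be a minimal complex surface of general type, and put $\chi=\chi(\mathcal O_S)$.

Rana, Tevelev and Urzúa [RTU] proved that the Craighero–Gattazzo surface is simply connected. This is a numerical Godeaux surface ($p_g=0$, $K^2=1$) whose algebraic fundamental group $\pi_1^{\rm alg}$ was known to be trivial [DW]. The difficulty is to pass from $\pi_1^{\rm alg}$ to $\pi_1$. According to the recent preprint [HW], there are surfaces with $\pi_1^{\rm alg}=1$ and $\pi_1$ infinite.

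The best previous results known to me are as follows.

- **Godeaux surfaces.** Here $\pi_1^{\rm alg}\cong\mathbb Z/n$ with $n\le5$ (Miyaoka, Reid [R1]). The equality $\pi_1=\pi_1^{\rm alg}$ is due to Reid for $n=4,5$, to Coughlan–Urzúa [CU] for $n=3$, and to Dias–Rito [DR] for $n=2$. For $n=1$ it was known only for particular families, such as those in [Ba, LP, RTU, SS]. An infinite $\pi_1$ had not been excluded [FR].
- **$p_g=0$ and $K^2=2,3$.** For $K^2=2$ one has $|\pi_1^{\rm alg}|\le9$ (Reid, Xiao). For $K^2=3$ there is no irregular finite étale cover [MP, Theorem 1.2]. Finiteness of $\pi_1$ is posed as an open problem in both cases in [BCP]. For $K^2=3$ even finiteness of $\pi_1^{\rm alg}$ was open.
- **Reid's conjecture** [R2] predicts that for $K^2<4\chi$ the fundamental group is finite or commensurable with that of a curve; see [FL] for the topological form. For $\pi_1^{\rm alg}$ it was known when $K^2<3\chi$ (Horikawa, Reid), and when $S$ has an irregular finite étale cover (Pardini [P], Xiao). See the introduction of [MP].

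We prove the following.

**Theorem 1.** *If $K_S^2<\frac{11}{3}\chi$, then $\pi_1(S)$ is finite, or has a finite-index subgroup isomorphic to the fundamental group of a compact Riemann surface of genus $\geq1$.*

**Corollary 2.** *If $p_g(S)=0$ and $K_S^2\le3$, then $\pi_1(S)$ is finite. It has order at most $9$ if $K_S^2=2$, and is cyclic of order at most $5$ if $K_S^2=1$. In particular, every numerical Godeaux surface with $H_1(S,\mathbb Z)=0$ is simply connected.*

*Proof.* Here $\chi=1$. The second alternative of Theorem 1 would give an irregular finite étale cover, which the results above exclude. So $\pi_1$ is finite and equals $\pi_1^{\rm alg}$. ∎

The corollary contains the main theorem of [RTU]. Its bound is sharp, since the Keum–Naie surfaces have $p_g=0$, $K^2=4$ and infinite $\pi_1$ (see [BCP]). For $3\chi\le K^2<\frac{11}3\chi$, Theorem 1 is new even for $\pi_1^{\rm alg}$. We do not settle the remaining range $\frac{11}3\chi\le K^2<4\chi$ of Reid's conjecture.

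**Method.** Following Atiyah, Gromov and Kollár, we use $L^2$ sections on the universal cover. We impose fat points along a Poisson process and intersect two random canonical curves through them. We then apply the residue theorem to products of three sections. This is an infinite version of Castelnuovo's argument.

Lemma 5.1 adapts the $e$-transform proofs of Kneser's theorem for subspaces [HLX, MZ]. The idea of dividing an order of vanishing among three factors is as in the cap set bound [EG].

## 2. Reduction to an $L^2$ inequality

Let $X$ be a smooth projective surface, and $Y\to X$ a connected unramified Galois cover with infinite group $\Gamma$. Bundles and metrics on $Y$ are pulled back from $X$. Normalise $\operatorname{vol}X=1$ and fix a relatively compact Borel fundamental domain $F\subset Y$. Its translates are called *cells*.

For a line bundle $E$, let $\mathcal H(E)$ be the Hilbert space of $L^2$ holomorphic sections on $Y$. For compact $Q\subset Y$, Cauchy's estimates give
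$$\sum_{\gamma\in\Gamma}\sup_{\gamma Q}|f|^2\le \mathrm{const}\cdot\|f\|^2,\tag{2.1}$$
and likewise for derivatives. So these sections tend to $0$ at infinity, and their products are again $L^2$.

For a closed subspace $M$ with orthonormal basis $(e_n)$, put
$$B_M(y)=\sum_n|e_n(y)|^2=\sup\{|f(y)|^2: f\in M,\ \|f\|\le1\}.$$
The zero set of $B_M$ is the base locus $\operatorname{Bs}M$. If $M$ is $\Gamma$-invariant, its von Neumann dimension is $\dim M=\int_FB_M$.

Atiyah's theorem [A] says that the $L^2$ Euler characteristic of $E$ equals $\chi(X,E)$. We use two consequences:
$$\dim\mathcal H(K_X)\ge\chi(\mathcal O_X),\qquad \dim\mathcal H(E)=\chi(X,E)\ \text{ if $E-K_X$ is ample}.\tag{2.2}$$
The first follows from Serre duality, because $Y$ has no nonzero $L^2$ holomorphic function. The second follows from Bochner–Kodaira vanishing on the complete manifold $Y$.

**Theorem 3.** *Suppose that $Y$ contains at most countably many compact irreducible curves. Let $L$ be a line bundle on $X$ such that $H^0(X,K_X-L)\neq0$ and $\mathcal H(L)$ has no base points. Then*
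$$L^2\ge\tfrac{11}{3}\dim\mathcal H(L).$$

*Proof of Theorem 1.* Assume that $\Gamma=\pi_1(S)$ is infinite. By [C] and [K, Theorem 4.1], there is an almost holomorphic map $S\dashrightarrow B$ with connected fibres and the following property. An irreducible subvariety through a very general point is contracted exactly when the fundamental group of its normalisation has finite image in $\Gamma$. As $\Gamma$ is infinite, $\dim B>0$.

Suppose $\dim B=1$. Then the map is a fibration, and $\Gamma$ is an extension of the orbifold fundamental group of $B$ by the finite image of $\pi_1$ of a general fibre [X]. An infinite orbifold group is virtually a surface group. Passing to the centraliser of the finite kernel, we see that $\Gamma$ is virtually a central extension of a surface group by a finite abelian group $A$. The extension class vanishes on an unramified cover of degree $|A|$. Hence $\Gamma$ is virtually a surface group.

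Suppose $\dim B=2$. Then the universal cover contains at most countably many compact irreducible curves. By (2.2), $\dim\mathcal H(K_S)\ge\chi>0$. The base ideal of $\mathcal H(K_S)$ is coherent and invariant, so it descends to $S$. Choose a sequence of blow-ups $\mu:X\to S$ that turns it into $\mathcal O_X(-D)$. Let $Y$ be the universal cover of $X$, and put $L=\mu^*K_S-D$.

Division by the equation of $D$ is a bounded equivariant injection $\mathcal H(K_S)\to\mathcal H(L)$ whose image has no base points. So $\dim\mathcal H(L)\geq\chi$, and Theorem 3 applies. Dividing the metric of $L$ by $B_{\mathcal H(L)}$ gives a semipositive metric, so $L$ is nef. Therefore
$$K_S^2\ge L\cdot\mu^*K_S\ge L^2\ge\tfrac{11}3\chi,$$
a contradiction. ∎

The rest of the paper proves Theorem 3. Put $V=\mathcal H(L)$ and $v=\dim V$, and fix $0\ne\theta\in H^0(X,K_X-L)$. The function $B_V$ is bounded above and below by positive constants, and $L$ is nef. Let $Y^\circ$ be the complement of the union of the compact curves. It has full measure.

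## 3. Random subspaces

A *random* object on $Y$ is a measurable $\Gamma$-equivariant function on a standard probability space with a measure-preserving $\Gamma$-action. We enlarge this space whenever we make new random choices. Auxiliary choices are made measurably and equivariantly, and statements hold almost surely.

The *intensity* of a random locally finite set $Z\subset Y$ is $\iota(Z)=\mathbb E\,\#(Z\cap F)$.

A *module* is a random closed subspace of $L^2(Y,E)$, of $\ell^2(Z,E)$, or of a finite direct sum of such spaces. Here $E$ is a Hermitian vector bundle. For a positive random operator $P$ put $\tau(P)=\mathbb E\operatorname{tr}(1_FP1_F)$. The dimension $\dim M$ of a module is $\tau$ of the orthogonal projection onto $M$. This extends the definition in §2, and $\dim\ell^2(Z,E)=\iota(Z)\operatorname{rk}E$.

For a bounded random operator $R$ we have the mass-transport identity
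$$\tau(R^*R)=\sum_\gamma\mathbb E\|1_{\gamma F}R1_F\|_{HS}^2=\sum_\gamma\mathbb E\|1_FR1_{\gamma^{-1}F}\|^2_{HS}=\tau(RR^*).$$
By polar decomposition it gives *rank–nullity*:
$$\dim M=\dim\ker(R|_M)+\dim\overline{RM}.$$
In particular, $\dim\overline{M+M'}+\dim(M\cap M')=\dim M+\dim M'$. A module of dimension $0$ is zero, so nested modules of equal finite dimension coincide. Dimension is continuous along monotone sequences of submodules of a module of finite dimension.

**Jets.** The *$T$-jet* of a section at $y$ is its class modulo $\mathfrak m_y^T$. These jets form a bundle $J^T$ of rank
$$c(T)=T(T+1)/2.$$
Let $\iota(Z)<\infty$, and let $n(z)$ be the number of points of $Z$ in the cell of $z$. By (2.1), the *weighted jet map*
$$\mathcal H(E)\to\ell^2(Z,J^T),\qquad f\mapsto\big(n(z)^{-1/2}j^T_zf\big)_{z\in Z},$$
has norm bounded by a deterministic constant. Its kernel on a module $M$ is denoted $M(-TZ)$. Thus
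$$\dim M(-TZ)\ge\dim M-c(T)\iota(Z).\tag{3.1}$$

We say that $M$ *interpolates $T$-jets on $Z$* if $M(-T(Z\setminus z))\to J^T_z$ is onto for every $z\in Z$. The jet map then has dense range, and (3.1) is an equality.

**Gaussian vectors.** A *Gaussian vector* of a module $M$ in $\mathcal H(E)$ or $\ell^2(Z)$ is a series $s=\sum\xi_ne_n$. Here $(e_n)$ is an orthonormal basis of $M$, and the $\xi_n$ are new independent standard complex Gaussians. The series converges pointwise, and locally uniformly for sections. Its conditional law does not depend on the basis, so $s$ is a random object. In general $s\notin M$.

For sections, $s(y)$ is conditionally Gaussian with variance $B_M(y)$. The suprema of $s$ and its derivatives on a compact set have moments of all orders.

**Poisson processes.** A Poisson process $\Pi$ with intensity measure $\lambda\cdot\mathrm{vol}$ is ergodic, because $\Gamma$ is infinite. We use Mecke's formula [LaP, Chapter 4]:
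$$\mathbb E\sum_{x_1,\dots,x_k\in\Pi\ \rm distinct}G(x_1,\dots,x_k,\Pi\setminus\{x_1,\dots,x_k\})=\lambda^k\int_{Y^k}\mathbb E\,G(x_1,\dots,x_k,\Pi)\,dx$$
for $G\geq 0$. The same facts hold on an invariant open subset of $Y$.

## 4. Random fat points

**Lemma 4.1.** *Let $E=K_X+L+H$ with $H$ ample. Then $\mathcal H(E)$ contains sections with arbitrarily prescribed jets, of any order, on any finite set $\Sigma\subset Y^\circ$.*

*Proof.* Let $V'\subset V$ consist of the sections vanishing to order $N$ on $\Sigma$. It has finite codimension in the ordinary sense, so $B_V-B_{V'}$ tends to $0$ at infinity. Hence $\operatorname{Bs}V'$ is compact, and the points of $\Sigma$ are isolated in it.

Choose a compactly supported smooth section $g$ of $E$ that is holomorphic near $\operatorname{Bs}V'$ and has the prescribed jets. Dividing the metric of $L$ by $B_{V'}+\epsilon B_V$ gives a smooth semipositive metric. The $L^2$ estimate on the complete Kähler manifold $Y$ [D, Chapter VIII] solves $\bar\partial u=\bar\partial g$ with a bound independent of $\epsilon$. A weak limit as $\epsilon\to0$ satisfies
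$$\int_Y|u|^2/B_{V'}<\infty.$$
So $u$ is $L^2$ and vanishes to order at least $N-1$ on $\Sigma$. Take $g-u$ with $N$ large. ∎

**Lemma 4.2.** *Let $Z\subset Y^\circ$ be a random set of finite intensity. Suppose that for each $z\in Z$ some $f\in V$ has $f(z)\ne0$ and vanishes to order $\geq N$ at all but finitely many points of $Z$. Then $N^2\iota(Z)\le L^2$.*

*Proof.* Consider the products $f^kg$, with $g$ given by Lemma 4.1 at $z$ and at the finitely many exceptional points. They show that $\mathcal H(kL+E)$ interpolates $kN$-jets on $Z$. By (2.2),
$$c(kN)\iota(Z)\le\chi(X,kL+E)=\tfrac12k^2L^2+O(k).$$
Let $k\to\infty$. ∎

Let $\Pi$ be a Poisson process of intensity $\lambda>0$. For $T\geq1$ and $x\in\Pi$ put
$$W=V(-T\Pi),\qquad W^x=V(-T(\Pi\setminus x)).$$

**Proposition 4.3.** *If $c(T)\lambda<v$, then $W$ generates jets of all orders at almost every point of $Y$. Consequently $W^x$ generates jets of all orders at $x$, for every $x\in\Pi$. In particular, $V$ interpolates $T$-jets on $\Pi$.*

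*Proof.* By (3.1) and ergodicity, $W\ne0$. Let $r(N)$ be the maximal rank of $W\to J^N_y$ over $y\in Y$. It is attained outside a proper analytic subset, and it is deterministic by ergodicity.

Suppose $r(N_0)<c(N_0)$ for some $N_0$. On some open set, all sections in $W$ then satisfy a nontrivial linear holomorphic differential equation, of order $d<N_0$ say. At a point where its symbol is nonzero, its derivatives give $c(N-d)$ independent relations among $N$-jets. Hence, for $N\ge N_0$,
$$r(N)\le c(N)-c(N-d)\le N_0N.$$

Take an independent Poisson process $\Pi'$ of intensity $\lambda'=\dim W/(2N_0N)$. By rank–nullity,
$$\dim W(-N\Pi')\ge\dim W-\lambda'r(N)>0.$$
So $V(-N\Pi')\ne0$ almost surely, by ergodicity. Its base locus is a null set. By Mecke's formula, no $z\in\Pi'$ is a base point of $V(-N(\Pi'\setminus z))$. Lemma 4.2 gives $N^2\lambda'\le L^2$, which is false for large $N$.

The assertion about $W^x$ follows from Mecke's formula. ∎

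*Remark.* Products of two elements of $W^x$ show that $\mathcal H(2L)$ interpolates $2T$-jets on $\Pi$. Letting $T\to\infty$ gives $\dim\mathcal H(2L)\ge4v$. In the setting of §2, $\mathcal H(2L)$ embeds in $\mathcal H(2K_S)$, which has dimension $K_S^2+\chi$ by $L^2$ Kawamata–Viehweg vanishing. This already proves Theorem 1 for $K_S^2<3\chi$, and hence Corollary 2 for $K_S^2\le2$.

**Proposition 4.4.** *Suppose $L^2<4v$ and $c(T+1)\lambda<v$. Then $\operatorname{Bs}W=\Pi$. Moreover, for each $k$ and almost every $(z_1,\dots,z_k)\in Y^k$, the sections of $W$ vanishing at the $z_i$ have no common zero outside $\Pi\cup\{z_1,\dots,z_k\}$.*

*Proof.* By Mecke's formula, an almost sure property of $\Pi$ also holds for $\Pi\cup\{z_1,\dots,z_k\}$ for almost all $z_i$. So the second assertion follows from the first.

The closed span of the spaces $W^x$ contains $W$ and interpolates $T$-jets on $\Pi$. Its dimension is therefore $\dim W+c(T)\lambda=v$, so it equals $V$.

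Suppose $y\in\operatorname{Bs}W\setminus\Pi$. Evaluation at $y$, restricted to $W^x$, is given by a linear form $D_x$ on $J^T_x$. Not all $D_x$ vanish, because $V$ has no base points. We exclude two cases. In local coordinates we regard linear forms on $J^T$ as differential operators of order less than $T$.

*Case 1: with positive probability, some such $y$ has two nonzero $D_x$.* Apply Mecke's formula. With positive probability, the pairs $(x,x')$ in a set of positive measure admit a relation
$$f(y)=Df(x)+D'f(x')\quad\text{for all }f\in W,\qquad D,D'\ne0.\tag{4.1}$$
The solutions $(x,x',y,D,D')$ form a locally closed analytic set. By Sard's theorem, we may choose $y,D,D'$ holomorphically in $(x,x')$ on some open set.

Pick a pair in this set at which the orders of $D$ and $D'$ are maximal and $W\to J^{T+1}_x\oplus J^{T+1}_{x'}$ is onto. The last condition holds almost everywhere, by Proposition 4.3 for $T+1$ and Mecke's formula.

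Differentiate (4.1) along a nonzero vector $(\xi,\xi')\in\ker dy$. We obtain
$$0=(D\partial_\xi+\dot D)f(x)+(D'\partial_{\xi'}+\dot D')f(x').$$
If $\xi\ne0$, then $D\partial_\xi$ has larger order than $\dot D$, and similarly if $\xi'\neq0$. So this is a nontrivial relation among $(T+1)$-jets, a contradiction.

*Case 2: with positive probability, some such $y$ has exactly one nonzero $D_x$.* Then $f(y)=D_xf(x)$ holds on every $W^{x'}$, hence on $V$. As before, we obtain on some open set $O$ a holomorphic, now deterministic, relation
$$f(y(x))=Df(x)\quad\text{for all }f\in V,\qquad y(x)\ne x,\quad D\neq0.$$
The same differentiation argument shows that $dy$ is generically invertible. Shrink $O$ so that $y$ is an open embedding and both $O$ and $y(O)$ inject into $X$. Extend $y$ equivariantly to $\Gamma O$.

Let $N>T$, and let $\Pi'$ be a Poisson process on $\Gamma O$ with $\iota(\Pi')=\lambda'<v/c(N)$. Then $V(-N\Pi')\ne0$. The set $Z=\Pi'\cup y(\Pi')$ lies in $Y^\circ$ and has intensity $2\lambda'$.

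By Mecke's formula, for $x\in\Pi'$ neither $x$ nor $y(x)$ is a base point of $V(-N(\Pi'\setminus x))$. The sections in this space vanish to order at least $N-T$ at all other points of $Z$. Lemma 4.2 gives $2\lambda'(N-T)^2\le L^2$. Letting $\lambda'\to v/c(N)$ and then $N\to\infty$ gives $4v\le L^2$, a contradiction. ∎

## 5. A Kneser inequality

Products in $\ell^2(Z)$ are taken pointwise. A module has *full support* if for each $z\in Z$ it contains a vector that is nonzero at $z$.

**Lemma 5.1.** *Let $\iota(Z)<\infty$, and let $A,B,C\subset\ell^2(Z)$ be modules with $AB\subset C$. Suppose that $A$ and $B$ have full support and that $C$ contains no nonzero finitely supported vector. Then $\dim A+\dim B\le\dim C$.*

*Proof.* **Multipliers.** Let $m:Z\to\mathbb C^*$ be a random function, possibly unbounded. Consider the module
$$\mathcal G=\{(a,ma):a\in A,\ ma\in\ell^2\}.$$
Both of its projections are injective. The first has dense image in $A$, because the vectors vanishing on $\{|m|>n\}$ form submodules whose codimension tends to $0$. Let $mA$ be the closure of the image of the second projection. Then $\dim mA=\dim\mathcal G=\dim A$. Moreover:

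(†) If the vectors $a\in A$ with $ma\in C$ are dense in $A$, then $mA\subset C$.

Indeed, $\mathcal G\cap(\ell^2\oplus C)$ then has dimension $\dim A$, so it equals $\mathcal G$.

These facts hold for arbitrary modules in $\ell^2(Z)$. Applying (†) to the vectors on whose support $m$ and $m'$ are bounded, and comparing dimensions, gives $m'(mA)=(m'm)A$. So multiplication by $m$ is a dimension-preserving automorphism of the lattice of modules. It preserves the absence of finitely supported vectors. By continuity of the product, $AB\subset C$ implies $(mA)(m'B)\subset(mm')C$.

**Gaussian multipliers.** Let $e=\sum\xi_na_n$ be a Gaussian vector of a module $A$ with full support. It is nowhere zero. For $b\in\ell^2$ we have $\sum_n\|a_nb\|^2\le\|b\|^2$. So if $b$ is chosen before the $\xi_n$, then $eb=\sum\xi_na_nb$ converges in $\ell^2$, and $a_nb$ is the conditional expectation of $\bar\xi_n\,eb$. With (†), this gives
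$$AB\subset C\iff eB\subset C\tag{5.1}$$
for modules $B,C$ chosen before the $\xi_n$.

**The $e$-transform.** Let $e_0$ be a Gaussian vector of $B$, and replace $B,C$ by $e_0^{-1}B,e_0^{-1}C$. We may then assume $A\subset C$.

Call a pair $(A',B')$, on an extension of the probability space, *admissible* if
$$A\subset A'\subset C,\qquad A'B'\subset C,\qquad\dim A'+\dim B'=\dim A+\dim B.$$
A *successor* of it is an admissible pair $(A'',B'')$, on a further extension, with $A''\supset A'$ and $B''\subset B'$.

Starting from $(A,B)$, choose successive pairs $(A_n,B_n)$ so that $\dim B_{n+1}$ is within $1/n$ of its infimum over all successors of $(A_n,B_n)$. On the inverse limit of the probability spaces, the pair $A'=\overline{\bigcup A_n}$, $B'=\bigcap B_n$ is admissible. No successor of it has a second member of smaller dimension.

Let $e$ be a Gaussian vector of $A'$. We have $eB'\subset C$ by (5.1), and $(eB')(e^{-1}A')\subset C$. Hence
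$$\big(\overline{A'+eB'},\ B'\cap e^{-1}A'\big)$$
is a successor. It follows that $eB'\subset A'$, and so $A'B'\subset A'$ by (5.1).

Suppose $b\in B'$ and $b(z)\ne0$. Multiplication by $b$ is a compact normal operator that preserves $A'$. Its spectral projection onto the functions supported on the finite set $\{b=b(z)\}$ is a norm limit of polynomials in it, so it also preserves $A'$. Since $A'$ has full support, we get a nonzero finitely supported vector in $A'\subset C$. This is impossible.

Thus $B'=0$, and $\dim A+\dim B=\dim A'\le\dim C$. ∎

## 6. Three analytic lemmas

These lemmas provide the control at infinity needed for the residue theorem.

**Lemma 6.1.** *Let $\Pi$ and $\Sigma$ be any random sets of finite intensity. Suppose that $V$ interpolates $T$-jets on $\Pi$, and that $W=V(-T\Pi)$ has no base point on $\Sigma$. For every $\epsilon>0$ there is a random $\Pi'\subset\Pi$ with $\iota(\Pi\setminus\Pi')<\epsilon$ such that $W'=V(-T\Pi')$ satisfies*
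$$\mathbb E\sum_{y\in\Sigma\cap F}\frac1{n(y)B_{W'}(y)}<\infty.$$
*Here $n(y)$ counts the points of $\Sigma$ in the cell of $y$.*

*Proof.* Put $\Sigma_0=\{y\in\Sigma:B_W(y)<\delta\}$ and $\eta=\iota(\Sigma_0)$. Then $\eta\to0$ as $\delta\to0$, and $V'=V(-\Sigma_0)$ has codimension at most $\eta$ in $V$.

Delete each point of $\Pi$ independently with probability $q$, and call the remaining set $\Pi^-$. For $x\in\Pi$, let $r(x)$ be the rank of $V'(-T(\Pi^-\setminus x))\to J^T_x$. It does not depend on whether $x$ was deleted.

The closure of the image of $V'$ in $\ell^2(\Pi,J^T)$ has dimension at least $c(T)\iota(\Pi)-\eta$. Restricting first to $\Pi^-$ and then to the deleted points, we see that this dimension is at most
$$(1-q)c(T)\iota(\Pi)+q\,\mathbb E\sum_{x\in\Pi\cap F}r(x).$$
So the points with $r(x)<c(T)$ have intensity at most $\eta/q$.

Let $\Pi'$ consist of those $x\in\Pi^-$ at which every unit vector of $J_x^T$ is the weighted jet of some $f\in V'(-T(\Pi^-\setminus x))$ with $\|f\|\le\Lambda$. Choose $q$ small, then $\delta$ small, then $\Lambda$ large. This gives $\iota(\Pi\setminus\Pi')<\epsilon$.

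Let $j:V\to\ell^2(\Pi',J^T)$ be the jet map with the weights of $\Pi$. Put $j_0=j|_{V'}$ and $G=j_0j_0^*$. The operator $G$ is injective, since $j_0$ has dense range. If $u=j_0f$ and $t>0$, then $\langle(G+t)^{-1}u,u\rangle\le\|f\|^2$. Hence
$$\tau\big((G+t)^{-1}\big)\le\Lambda^2c(T)\iota(\Pi).$$
The operators $R_t=j_0^*(G+t)^{-1}j:V\to V'$ therefore satisfy
$$\tau(R_tR_t^*)\le\|j\|_\infty^2\,\tau\big((G+t)^{-1}\big)\le\mathrm{const},$$
where $\|j\|_\infty$ is a deterministic bound for $\|j\|$.

Let $k_y\in V$ be the reproducing kernel at $y$, so that $\|k_y\|^2=|k_y(y)|=B_V(y)$. The adjoint of weighted evaluation on $\Sigma$ is uniformly bounded, and it sends a unit vector at $y$ to $n(y)^{-1/2}k_y$. Composing it with $R_t$ and using the mass-transport identity gives
$$\mathbb E\sum_{y\in\Sigma\cap F}n(y)^{-1}\|R_tk_y\|^2\le\mathrm{const}.$$
By Fatou's lemma the same bound holds with $\|R_tk_y\|$ replaced by $N_y=\liminf_{t\to0}\|R_tk_y\|$.

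A suitable weak limit $g\in V'$ of the vectors $R_tk_y$ has $\|g\|\le N_y$ and
$$jg=\lim_{t\to0}G(G+t)^{-1}jk_y=jk_y.$$
So $k_y-g\in W'$. If $y\in\Sigma_0$, then $g(y)=0$, and therefore $1/B_{W'}(y)\le\mathrm{const}\cdot(1+N_y^2)$. At the other points of $\Sigma$ we have $B_{W'}\ge B_W\ge\delta$. ∎

**Lemma 6.2.** *There is an absolute constant $\kappa\geq1$ with the following property. Let $f$ be holomorphic near the ball $\{|z|\le16\}\subset\mathbb C^2$, with $|f|\le1$ and $|f(0)|\ge1/M$, where $M\ge2$.*

*(a) Every complex line through $0$ contains a circle $|z|=r$, with $3\le r\le4$, on which $|f|\ge M^{-\kappa}$.*

*(b) There is a set $\Sigma$ of at most $M^\kappa$ zeros of $f$ in $|z|\le 4$, avoiding any prescribed countable set, with the following property. Let $g$ be holomorphic near the same ball, with $|g|\le1$, and with $|g|\ge e^{-k}$ on $\Sigma$, where $k\ge1$. Then for some $r\in[1,2]$,*
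$$|f|+|g|\ge\exp(-k^2M^\kappa)\quad\text{on the sphere }|z|=r.$$

*Proof.* Let $h$ be holomorphic near the disc $|\zeta|\le R$, with $|h|\le1$ and $|h(0)|\ge e^{-k}$. By Jensen's formula it has at most $2k$ zeros $a_i$ in $|\zeta|<R/2$. Dividing by the Blaschke product of that disc and applying Harnack's inequality gives
$$|h(\zeta)|\ge e^{-3k}\prod_i\frac{|\zeta-a_i|}R\qquad(|\zeta|\le R/4).\tag{6.1}$$
Part (a) follows with $R=16$, because $\int_3^4\log\big|r-|a_i|\big|\,dr$ is bounded below by an absolute constant.

We prove (b). All implied constants are absolute. Given a line through $0$, choose unitary coordinates $(t,\zeta)$ in which it is $t=0$. By (a) and Cauchy's estimate, there is $\delta=M^{-O(1)}\le1$ with $|f|\ge\delta$ on $\{|t|\le\delta,\ |\zeta|=r\}$. On the corresponding bidisc, Weierstrass preparation gives
$$f=u\prod_{i=1}^n(\zeta-\zeta_i(t)),\qquad n=O(\log M),\qquad |u|\ge\delta8^{-n}=M^{-O(1)}.$$

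Choose $M^{O(1)}$ lines so that the tubes $|t|\le\delta/8$ cover the ball $|z|\le2$. Choose them to miss the nonzero points of the prescribed set. Let $\Sigma$ consist of all the points $(0,\zeta_i(0))$. Tubes with $n=0$ can be ignored, since $|f|\ge M^{-O(1)}$ there.

For each line, $h(t)=\prod_ig(t,\zeta_i(t))$ is holomorphic, with $|h|\le1$ and $|h(0)|\ge e^{-kn}$. It has at most $2kn$ zeros $t_l$ in $|t|<\delta/2$. Let $\Theta$ be the set of all points $(t_l,\zeta_i(t_l))$, over all the lines. Then $\#\Theta\le kM^{O(1)}$.

Put $\epsilon=\exp(-k^2M^\kappa)$ with $\kappa$ large. Suppose that $z=(t,\zeta)$ has $|z|\le2$, $|t|\le\delta/8$ and $|f(z)|+|g(z)|\le\epsilon$. We deduce in turn:

1. Some root $\zeta_i(t)$ is within $M^{O(1)}\epsilon^{1/n}$ of $\zeta$. Hence $|h(t)|\le M^{O(1)}\epsilon^{1/n}$.
2. By (6.1), $h$ has a zero $t_l$ within $M^{O(1)}\epsilon^{1/(2kn^2)}$ of $t$.
3. Hence $|f(t_l,\zeta)|\le M^{O(1)}\epsilon^{1/(2kn^2)}$, and $z$ is within $M^{O(1)}\epsilon^{1/(2kn^3)}$ of $\Theta$.

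For a sufficiently large absolute $\kappa$, the last distance is less than $1/(4\#\Theta+4)$. Some sphere $|z|=r$ with $1\le r\le2$ is farther than this from $\Theta$, and it has the required property. ∎

**Charts.** Fix $0<\rho<1/100$ so small that
$$\nu:=\frac{\log40}{\log(2/\rho)}\le\frac1{8\kappa}.$$
Choose finitely many charts on $X$, each defined near the closed unit ball and trivialising $L$, whose balls of radius $\rho/2$ cover $X$. Index all their lifts to $Y$ by $\alpha$. Write $y_\alpha$ for the centre and $B_\alpha(r)$ for the ball of radius $r$.

A *weight* is a random family of numbers $w_\alpha\ge2$ with $\mathbb E(\log w_\alpha)^2<\infty$.

**Lemma 6.3.** *Let $w$ be a weight. Every module $M\subset V$ has submodules of arbitrarily small codimension on which*
$$\sum_\alpha w_\alpha^2\sup_{B_\alpha(1/2)}|f|^2<\infty.$$

*Proof.* Whenever $w_\alpha>\Lambda$, impose vanishing to order $\lceil\log_2w_\alpha\rceil$ at $y_\alpha$. By (3.1) and the moment condition, the codimension tends to $0$ as $\Lambda\to\infty$. The Schwarz lemma gives $w_\alpha\sup_{B_\alpha(1/2)}|f|\le\Lambda\sup_{B_\alpha(1)}|f|$ for all $\alpha$. Now apply (2.1). ∎

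## 7. Two random curves

We may assume $L^2<4v$, since otherwise Theorem 3 holds. Fix $T$ and $\lambda$ with $c(T+1)\lambda<v$, and fix $\epsilon>0$. Let $\Pi$, $W$ and $W^x$ be as in §4.

**Proposition 7.1.** *There are a random set $\Pi_2\subset\Pi$ with $\iota(\Pi_2)>\lambda-2\epsilon$, and random holomorphic sections $s_1,s_2$ of $L$, with the following properties. Put*
$$\mathcal C=\{s_1=0\},\qquad Z=\{s_1=s_2=0\},\qquad Z'=Z\setminus\Pi_2.$$

*(a) The curve $\mathcal C$ is reduced and has no compact irreducible component. The set $Z$ is discrete, and $\theta$ has no zero on it.*

*(b) At each $x\in\Pi_2$, the ideal $(s_1,s_2)$ has colength $T^2$ and contains $\mathfrak m_x^{2T}$. At the points of $Z'$ the intersection is transversal.*

*(c) Sections in $W$ take arbitrary values on any finite subset of $Z'$.*

*(d) $\iota(Z')+T^2\iota(\Pi_2)\le L^2$.*

*(e) There are a weight $w$ and balls $D_\alpha$ with $B_\alpha(\rho/2)\subset D_\alpha\subset B_\alpha(1/4)$ such that*
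$$|s_1|+|s_2|\ge1/w_\alpha\ \text{ on }\partial D_\alpha,\qquad|\nabla s_1|,|\nabla s_2|\le w_\alpha\ \text{ on }B_\alpha(1/2).$$
*Also, every holomorphic function $g$ on $B_\alpha(1)$ satisfies*
$$\sup_{B_\alpha(\rho/2)}|g|\le w_\alpha\sup_{B_\alpha(1/2)}|gs_1|.$$

*Proof.* For any $\Pi'\subset\Pi$, the space $V(-T\Pi')$ contains $W$, and it contains $W^x$ for $x\in\Pi\setminus\Pi'$. By Propositions 4.3 and 4.4, its base locus is exactly $\Pi'$.

**Construction of $s_1$.** Apply Lemma 6.1 with $\Sigma=\{y_\alpha\}$. We get $\Pi_1\subset\Pi$ such that $W_1=V(-T\Pi_1)$ has $\mathbb E[1/B_{W_1}(y_\alpha)]<\infty$. Let $s_1$ be a Gaussian vector of $W_1$. Then $\mathbb E|s_1(y_\alpha)|^{-1}<\infty$.

In the chart $\alpha$, put $m(r)=\sup_{B_\alpha(r)}|s_1|$ and $Q=m(1)/|s_1(y_\alpha)|$. Cauchy–Schwarz gives $\mathbb EQ^{1/2}<\infty$. Since $\log m(r)$ is convex in $\log r$,
$$m(20\rho)/m(\rho/2)\le Q^\nu.$$
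Put $M_\alpha=2+Q^\nu$. By the choice of $\rho$, we have $\mathbb EM_\alpha^{4\kappa}<\infty$.

Choose $y'\in\overline{B_\alpha(\rho/2)}$ with $|s_1(y')|=m(\rho/2)$. Apply Lemma 6.2 to
$$f(z)=s_1(y'+\rho z)/m(20\rho),\qquad M=M_\alpha.$$
We obtain finite sets $\Sigma_\alpha\subset\mathcal C\setminus\Pi$, whose union $\Sigma$ has finite intensity.

**Construction of $s_2$, and (e).** Apply Lemma 6.1 to $\Pi_1$ and this $\Sigma$. We get $\Pi_2\subset\Pi_1$. Let $s_2$ be a Gaussian vector of $W_2=V(-T\Pi_2)$.

By Lemma 6.1 and Cauchy–Schwarz, $\sum_{y\in\Sigma\cap F}B_{W_2}(y)^{-1/2}$ has a finite moment of order $1/2$. By the conditional Jensen inequality, so does $\sum_{y\in\Sigma\cap F}|s_2(y)|^{-1}$. Each chart meets finitely many cells. Hence
$$k_\alpha=1+\log^+\Big(\big(1+\sup_{B_\alpha(1)}|s_2|\big)\sum_{y\in\Sigma_\alpha}|s_2(y)|^{-1}\Big)$$
has moments of all orders. It follows that $k_\alpha^2M_\alpha^\kappa$ has a finite second moment.

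Apply Lemma 6.2(b) to $s_2(y'+\rho z)/(1+\sup_{B_\alpha(1)}|s_2|)$. It gives a ball $D_\alpha$ centred at $y'$, with radius in $[\rho,2\rho]$. Take
$$w_\alpha=\Big(2+|s_1(y_\alpha)|^{-1}+\sup_{B_\alpha(1/2)}(|\nabla s_1|+|\nabla s_2|)\Big)\exp(k_\alpha^2M_\alpha^\kappa).$$
This is a weight, and the first two inequalities in (e) hold. The last one follows from Lemma 6.2(a) and the maximum principle on lines through $y'$.

**Proof of (a) and (b).** A Gaussian section is almost surely transversal to zero on any previously chosen submanifold without base points. Indeed, write it locally as $\xi_1e_1+s'$ with $e_1\ne0$, and apply Sard's theorem to $-s'/e_1$. It is also nonzero on any previously chosen countable set without base points.

Thus $\mathcal C$ is reduced, and it contains no compact curve and no component of $\{\theta=0\}$. Outside $\Pi_2$, the section $s_2$ is transversal to zero on the smooth part of $\mathcal C$. There it also avoids $\Pi$, the singular points of $\mathcal C$, and $\mathcal C\cap\{\theta=0\}$. Finally, $\theta$ has no zero on $\Pi$.

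At $x\in\Pi_2$, Proposition 4.3 shows that $W$ generates $\mathfrak m_x^T/\mathfrak m_x^{T+1}$. So the leading forms of $s_1$ and $s_2$ are almost surely coprime binary forms of degree $T$. This proves (b).

**Proof of (c).** Use induction on the size $k$ of the subset. The case $k=1$ holds because $Z'\cap\Pi=\emptyset$.

Let $\mathcal N\subset Y^k$ be the exceptional null set of Proposition 4.4. It depends only on $\Pi$. To pass from $k$ to $k+1$, it suffices to show that no $k$-tuple from $Z'$ that imposes independent conditions on $W$ lies in $\mathcal N$.

Cover the set of independent tuples by countably many open sets $O$, on each of which the matrix $(e_i(z_l))$ is invertible for some orthonormal $e_1,\dots,e_k\in W$. Write $s_1=\sum_{i\le k}\xi_ie_i+s'$ and condition on $s'$. The equations $s_1(z_1)=\dots=s_1(z_k)=0$ become $\xi=\Psi(z)$, with $\Psi:O\to\mathbb C^k$ holomorphic. By the coarea formula, $\mathcal N\cap\mathcal C^k\cap O$ almost surely has $2k$-dimensional Hausdorff measure zero.

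The equations for $s_2$ similarly become $\xi'=\Psi'(z)$. The set $\Psi'(\mathcal N\cap\mathcal C^k\cap O)$ is Lebesgue null in $\mathbb C^k$, so it almost surely misses $\xi'$.

**Proof of (d).** Let $\omega$ be the Chern form of $L$, and write $dd^c=\frac i{2\pi}\partial\bar\partial$. For $t>0$, the form
$$\omega_t=\omega+dd^c\log(|s_1|^2+|s_2|^2+tB_V)$$
is smooth and semipositive. The difference $\omega_t^2-\omega^2$ is the differential of a random $3$-form whose coefficients and their derivatives have finite moments. The expectation of that $3$-form descends to $X$.

Choose a compactly supported continuous $\phi\ge0$ with $\sum_\gamma\phi\circ\gamma=1$. Stokes' theorem on $X$ gives $\mathbb E\int\phi\,\omega_t^2=L^2$.

Since $Z$ is discrete, $\omega_t^2$ converges weakly, as $t\downarrow0$, to the intersection cycle of $s_1$ and $s_2$. This is the continuity of the Monge–Ampère operator under decreasing limits with isolated poles, together with King's formula (see [D, Chapter III]). Fatou's lemma gives (d). ∎

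## 8. Residues and the proof of Theorem 3

For a holomorphic section $\sigma$ of $K_X+2L$ on $Y$, let $\operatorname{Res}_z\sigma$ be its Grothendieck residue with respect to $(s_1,s_2)$. We use three standard facts [GH, Chapter 5, §1].

1. At a transversal point the residue is $\sigma(z)/\Delta(z)$, where $\Delta=ds_1\wedge ds_2$.
2. The residue pairing on $\mathcal O_z/(s_1,s_2)$ is nondegenerate.
3. Up to a universal nonzero constant, the residue is the integral of the closed form $\sigma\wedge\beta$ over a small sphere about $z$. Here, in any holomorphic trivialisation of $L$,
$$\beta=\frac{\bar s_1\,d\bar s_2-\bar s_2\,d\bar s_1}{(|s_1|^2+|s_2|^2)^2}.$$
This formula defines a global $L^{-2}$-valued form on $Y\setminus Z$.

Call $a\in V$ *rapid* if $\sum_\alpha w_\alpha^{12}\sup_{B_\alpha(1/2)}|a|^2<\infty$. By Lemma 6.3 for the weight $w^6$, every module in $V$ has submodules of arbitrarily small codimension that consist of rapid sections.

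**Lemma 8.1.** *Let $a,b,c\in V$, with $a$ rapid. If $\sum_{z\in Z}\operatorname{Res}_z(\theta abc)$ converges absolutely, then its sum is zero.*

*Proof.* Put $\sigma=\theta abc$. Choose smooth cutoffs $0\le\psi_\alpha\le1$ that equal $1$ on $D_\alpha$, are supported within distance $1/(8w_\alpha^2)$ of it, and satisfy $|d\psi_\alpha|=O(w_\alpha^2)$. On the support of $d\psi_\alpha$, Proposition 7.1(e) gives $|s_1|+|s_2|\ge1/(2w_\alpha)$, and so $|\beta|=O(w_\alpha^4)$. By Cauchy–Schwarz and (2.1),
$$\sum_\alpha\int|d\psi_\alpha\wedge\sigma\wedge\beta|\le\mathrm{const}\sum_\alpha w_\alpha^6\sup_{B_\alpha(1/2)}|ab|<\infty.\tag{8.1}$$

For a finite set $I$ of charts, put $\psi_I=1-\prod_{\alpha\in I}(1-\psi_\alpha)$. This function has compact support and is locally constant near $Z$. Stokes' theorem gives
$$\sum_z\psi_I(z)\operatorname{Res}_z\sigma=\mathrm{const}\int d\psi_I\wedge\sigma\wedge\beta.$$
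As $I$ exhausts the charts, $\psi_I$ eventually equals $1$ on any given compact set. The right side tends to $0$ by (8.1) and dominated convergence. ∎

**Lemma 8.2.** *Restriction of $V$ to $Z'$ is injective.*

*Proof.* The kernel is a module, so it suffices to show that every rapid section $a$ in it is zero.

Let $x\in\Pi_2$ and $b,c\in W^x$. The residues of $\theta abc$ vanish on $Z'$. They also vanish on $\Pi_2\setminus x$, where $bc$ vanishes to order at least $2T$. By Lemma 8.1, $\operatorname{Res}_x(\theta abc)=0$.

The jets of $b$ and $c$ at $x$ are arbitrary by Proposition 4.3, and $\theta(x)\ne0$. Nondegeneracy of the residue pairing gives $a\in(s_1,s_2)$ at $x$. The same holds on $Z'$ by transversality.

Thus $a/s_2$ extends to a holomorphic function on $\mathcal C$. The maximum principle and Proposition 7.1(e) give
$$\sup_{\mathcal C\cap D_\alpha}|a/s_2|\le w_\alpha\sup_{B_\alpha(1/2)}|a|.$$
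So this function tends to $0$ at infinity. As $\mathcal C$ has no compact irreducible component, $a$ vanishes on $\mathcal C$.

Since $\mathcal C$ is reduced, $a/s_1$ is a holomorphic function on $Y$. It tends to $0$ at infinity by the last inequality of Proposition 7.1(e). Hence $a=0$. ∎

*Proof of Theorem 3.* Put $p=\lceil2T/3\rceil$ and $U=V(-p\Pi_2)$. Then $U\supset W$, and
$$u:=\dim U\ge v-c(p)\lambda.$$
Trivialise the line bundles over $Z'$ equivariantly by unit vectors. Let $n(z)$ count the points of $Z'$ in the cell of $z$. Define modules in $\ell^2(Z')$ by
$$A=\overline{\{n^{-1/2}b|_{Z'}:b\in U\}},\qquad C=\overline{\operatorname{span}}\,(AA).$$
By Lemma 8.2, $\dim A=u$. By Proposition 7.1(c), $A$ has full support.

For $a\in U$ put $\varphi_a=(n\theta a/\Delta)|_{Z'}$. Suppose that $a$ is rapid and $\varphi_a\in\ell^2$. For $b,c\in U$, the product $abc$ vanishes to order at least $3p\ge2T$ on $\Pi_2$, so it contributes no residues there. Lemma 8.1 therefore gives
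$$\sum_{z\in Z'}\varphi_a(z)g(z)=0\qquad\text{for all }g\in C.\tag{8.2}$$

For every $\eta>0$ there is a submodule $U_\eta\subset U$ of codimension less than $\eta$ that consists of rapid sections and on which $a\mapsto\varphi_a$ is a bounded operator to $\ell^2$. To construct it, apply Lemma 6.3 and also impose vanishing at the points of $Z'$ where $n^2/|\Delta|>\Lambda$. The intensity of these points tends to $0$ as $\Lambda\to\infty$.

This operator is injective by Lemma 8.2. By (8.2), the complex conjugate of its image is orthogonal to $C$. Letting $\eta\to0$, we obtain
$$\dim C\le\iota(Z')-u.$$

The modules $U_\eta$ span a dense subspace of $U$. By Proposition 7.1(c), the vectors $\varphi_a$ in (8.2) therefore take arbitrary values on any finite subset of $Z'$. So $C$ contains no nonzero finitely supported vector, and Lemma 5.1 gives $\dim C\ge2u$.

Combining these inequalities with Proposition 7.1(d), we get
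$$3\big(v-c(p)\lambda\big)\le3u\le\iota(Z')\le L^2-T^2(\lambda-2\epsilon).$$
Let $\epsilon\to0$ and $\lambda\to v/c(T+1)$, and then let $T\to\infty$. We have $T^2\lambda\to2v$ and $c(p)\lambda\to\frac49v$. Hence
$$L^2\ge2v+3\big(1-\tfrac49\big)v=\tfrac{11}3v.$$
This proves Theorem 3, and with it Theorem 1 and Corollary 2. ∎

## References

[A] M. F. Atiyah, *Elliptic operators, discrete groups and von Neumann algebras*, Astérisque 32–33 (1976).

[Ba] R. Barlow, *A simply connected surface of general type with $p_g=0$*, Invent. Math. 79 (1985).

[BCP] I. Bauer, F. Catanese, R. Pignatelli, *Surfaces of general type with geometric genus zero: a survey*, arXiv:1004.2583.

[C] F. Campana, *Remarques sur le revêtement universel des variétés kählériennes compactes*, Bull. Soc. Math. France 122 (1994).

[CU] S. Coughlan, G. Urzúa, *On $\mathbb Z/3$-Godeaux surfaces*, arXiv:1609.02177.

[D] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book.

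[DR] E. Dias, C. Rito, *$\mathbb Z/2$-Godeaux surfaces*, arXiv:2009.12645.

[DW] I. Dolgachev, C. Werner, *A simply connected numerical Godeaux surface with ample canonical class*, J. Algebraic Geom. 8 (1999); erratum, 10 (2001).

[EG] J. Ellenberg, D. Gijswijt, *On large subsets of $\mathbb F_q^n$ with no three-term arithmetic progression*, Ann. of Math. 185 (2017).

[FL] M. Falla Luza, *The geography of Chern slopes with prescribed fundamental group*, arXiv:2608.25306.

[FR] M. Franciosi, S. Rollenske, *Canonical rings of Gorenstein stable Godeaux surfaces*, arXiv:1611.06810.

[GH] P. Griffiths, J. Harris, *Principles of Algebraic Geometry*, Wiley, 1978.

[HLX] X.-D. Hou, K. H. Leung, Q. Xiang, *A generalization of an addition theorem of Kneser*, J. Number Theory 97 (2002).

[HW] W. Hu, P. Wu, *Projective surfaces with infinite fundamental group and trivial profinite completion*, arXiv:2611.17847.

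[K] J. Kollár, *Shafarevich maps and plurigenera of algebraic varieties*, Invent. Math. 113 (1993).

[LaP] G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.

[LP] Y. Lee, J. Park, *A simply connected surface of general type with $p_g=0$ and $K^2=2$*, Invent. Math. 170 (2007).

[MP] M. Mendes Lopes, R. Pardini, *On the algebraic fundamental group of surfaces with $K^2\le3\chi$*, arXiv:math/0512483.

[MZ] D. Mirandola, G. Zémor, *Critical pairs for the product Singleton bound*, arXiv:1501.06419.

[P] R. Pardini, *The Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese dimension*, Invent. Math. 159 (2005).

[R1] M. Reid, *Surfaces with $p_g=0$, $K^2=1$*, J. Fac. Sci. Univ. Tokyo 25 (1978).

[R2] M. Reid, *$\pi_1$ for surfaces with small $K^2$*, Lecture Notes in Math. 732 (1979).

[RTU] J. Rana, J. Tevelev, G. Urzúa, *The Craighero–Gattazzo surface is simply connected*, Compos. Math. 153 (2017).

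[SS] F.-O. Schreyer, I. Stenger, *An 8-dimensional family of simply connected Godeaux surfaces*, arXiv:2009.05357.

[X] G. Xiao, *$\pi_1$ of elliptic and hyperelliptic surfaces*, Internat. J. Math. 2 (1991).
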